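\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bR{\mathbb{R}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cL{\mathcal{L}}
\def\cM{\mathcal{M}}
\def\cT{\mathcal{T}}
\def\e{\varepsilon}
\def\la{\lambda}
\def\ls{\lesssim}
\def\lap{\lessapprox}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\step}[1]{\smallskip\noindent{\it Step #1.}}
\newcommand{\pf}{\noindent{\bf Proof:} }

\begin{document}

\title{SPDEs with fractional noise in space:\\ the optimal regularity of the diffusion coefficient}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the stochastic wave and heat equations on $\bR$ with a multiplicative Gaussian noise, white in time and fractional in space with index $1/4<H<1/2$. Let $1\le\beta\le2$. We show that a unique strong solution exists for all diffusion coefficients of class $\cC^\beta$ if and only if $\beta\ge\frac1{2H}$ for the wave equation, and $\beta\ge\frac1{2H}-\frac14$ for the heat equation. Below these thresholds we give coefficients for which there is no strong solution. In particular, the Lipschitz condition is sufficient for the heat equation exactly when $H\ge2/5$, and is never sufficient for the wave equation.
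\end{abstract}

\noindent{\em MSC 2020:} Primary 60H15; secondary 60H05, 60G22

\vspace{2mm}
\noindent{\em Keywords:} stochastic wave equation; stochastic heat equation; rough noise; pathwise uniqueness; strong solution

\section{Introduction}

This article is concerned with the stochastic wave equation
\begin{equation}
\frac{\partial^2u}{\partial t^2}=\frac{\partial^2u}{\partial x^2}+\sigma(u)\dot X,\qquad u(0,\cdot)=u_0,\quad\frac{\partial u}{\partial t}(0,\cdot)=v_0,
\label{wave}\tag{SWE}
\end{equation}
and the stochastic heat equation
\begin{equation}
\frac{\partial u}{\partial t}=\frac12\frac{\partial^2u}{\partial x^2}+\sigma(u)\dot X,\qquad u(0,\cdot)=u_0,
\label{heat}\tag{SHE}
\end{equation}
on $[0,T]\times\bR$. The Gaussian noise $X$ is white in time, and its spatial covariance is that of a fractional Brownian motion with index $H\in(1/4,1/2)$ (see Section \ref{s-noise}). The initial data are deterministic, bounded and $H$-H\"older continuous. The fundamental solutions are $G_t(x)=\frac121_{\{|x|<t\}}$ and $G_t(x)=(2\pi t)^{-1/2}e^{-x^2/(2t)}$, respectively.

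Let $\cC^1$ denote the class of Lipschitz functions on $\bR$. For $1<\beta\le2$, let $\cC^\beta$ consist of the Lipschitz functions whose derivative is globally H\"older continuous of order $\beta-1$. These classes decrease with $\beta$. Put
$$\beta_*=\frac1{2H}\quad\mbox{for \eqref{wave}},\qquad\qquad\beta_*=\frac1{2H}-\frac14\quad\mbox{for \eqref{heat}}.$$
Our main result is the following.

\begin{theorem}\label{main}
Let $1/4<H<1/2$ and $1\le\beta\le2$. The following statements hold for both \eqref{wave} and \eqref{heat}.

(a) If $\beta\ge\beta_*$ and $\sigma\in\cC^\beta$, then pathwise uniqueness holds and there is a strong solution $u$. It is $L^2(\Omega)$-continuous and, for every $p\ge2$,
\begin{gather}
\sup_{t\le T,\,x\in\bR}E|u(t,x)|^p<\infty,\label{b1}\\
\sup_{t\le T,\,x\in\bR}\int_0^t\!\int_{\bR^2}G_{t-s}^2(x-y)\frac{\big(E|u(s,y)-u(s,z)|^p\big)^{2/p}}{|y-z|^{2-2H}}\,dy\,dz\,ds<\infty.\label{b2}
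\end{gather}

(b) If $\beta<\beta_*$, there exist a bounded function $\sigma\in\cC^\beta$ and constant initial data such that, for every $T>0$, there is no strong solution and pathwise uniqueness fails. For \eqref{heat}, one can take $\sigma\ge1$.
\end{theorem}

In particular, \eqref{heat} is well-posed for every Lipschitz function $\sigma$ if and only if $H\ge2/5$, while \eqref{wave} has this property for no $H\in(1/4,1/2)$. For space-time white noise, which corresponds to $H=1/2$, both equations have it.

We use the following terminology. A filtration $(\cF_t)$ is {\em admissible} if $X$ is adapted to it and the increments of $X$ after time $t$ are independent of $\cF_t$. A {\em solution} is a random field $u$, predictable for an admissible filtration, which satisfies \eqref{b1} and \eqref{b2} for all $p\ge2$ and, for each $(t,x)$,
\begin{equation}\label{mild}
u(t,x)=w(t,x)+\int_0^t\!\int_\bR G_{t-s}(x-y)\sigma(u(s,y))X(ds,dy)\quad\mbox{a.s.}
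\end{equation}
Here $w$ solves the equation with $\sigma=0$. The solution is {\em strong} if it is adapted to the completed filtration of $X$. {\em Pathwise uniqueness} means that, on any probability space, two solutions with the same noise, filtration and initial data agree.

The starting point is the theorem of Balan, Jolis and Quer-Sardanyons \cite{BJQ}, who obtained a unique strong solution in this class when $\sigma$ is affine. Hu, Huang, L\^e, Nualart and Tindel \cite{HHLNT} treated \eqref{heat} for $\sigma\in\cC^2$ with $\sigma(0)=0$ and initial data which are integrable to a high power. Liu, Hu and Wang \cite{LHW} proved the analogous result for \eqref{wave}. Hu and Wang \cite{HW} removed the condition $\sigma(0)=0$ for \eqref{heat}. Their uniqueness theorem requires the nonlinear part of the coefficient to decay in $x$, so for coefficients depending only on $u$ it covers the affine case. For Lipschitz $\sigma$, the articles \cite{HW,LHW} give existence in the probabilistically weak sense. To our knowledge, the lowest regularity previously allowed for strong solutions is that of Gerencs\'er \cite{Ger}, who proved well-posedness of the analogue of \eqref{heat} on the torus for $\beta>\frac1{2H}$. Theorem \ref{main} lowers this exponent to its optimal value, includes the endpoint, and applies on the whole line to both equations. We know of no earlier counterexample for this noise.

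The thresholds have a heuristic explanation. Let $d=u-v$ be the difference of two solutions. Since $u$ varies by about $h^H$ over a distance $h$, the function $\sigma(u)-\sigma(v)$ can oscillate with amplitude $|d|^\beta$ on the scale $|d|^{1/H}$. Its product with $\dot X$ then resembles a white noise with coefficient $|d|^\gamma$, where
\begin{equation}\label{gamma}
\gamma=\beta-\frac\alpha H,\qquad\alpha=\frac12-H\in(0,1/4).
\end{equation}
A related emergence of white noise from a rougher noise is studied in \cite{DG}. The condition $\beta\ge\beta_*$ reads $\gamma\ge1$ for \eqref{wave} and $\gamma\ge3/4$ for \eqref{heat}.

The exponent $3/4$ is well known for the heat equation with white noise. Mytnik and Perkins \cite{MP} proved pathwise uniqueness for H\"older exponents above $3/4$, Mueller, Mytnik and Perkins \cite{MMP} disproved it below $3/4$, and Li, Xiong and Yang \cite{LXY} recently settled the endpoint. These results do not apply to our noise, and our proofs are different. For uniqueness we follow the principle of Yamada and Watanabe \cite{YW} of estimating an $L^1$ norm, but we regularize this norm by a Moreau envelope in a negative Sobolev space. For part (b), we compare the solutions driven by two almost identical noises, an idea which goes back to Tsirelson \cite{Ts}. For the heat equation, the picture of small clusters which grow before they can cancel comes from \cite{MMP}; we implement it by a Lyapunov function on a tree of intervals. We do not address uniqueness in law in case (b), nor coefficients which are not Lipschitz.

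Section \ref{s2} contains the estimates for stochastic integrals. Parts (a) and (b) of Theorem \ref{main} are proved in Sections \ref{s3} and \ref{s4}. Two auxiliary results are deferred to Appendices \ref{appA} and \ref{appB}.

We end with some notation. We write $\|\cdot\|_p$ for the norm of $L^p(\Omega)$, $W^r$ for the $L^2$-Sobolev space of order $r$ on $\bR$, $\widehat g$ for the Fourier transform, and $\Delta_hg(x)=g(x+h)-g(x)$. The relation $A\ls B$ means $A\le CB$, and the positive constants $c,C$ may change from line to line. For an interval $I$, we denote by $\bar g_I$ the mean of $g$ on $I$, and by $I/2$ and $I/4$ the concentric intervals of lengths $|I|/2$ and $|I|/4$.

\section{The noise and the stochastic integral}\label{s2}

In Section \ref{s-noise} we recall the definition of the noise and some properties of the associated norm. In Section \ref{s-mom} we give moment bounds for stochastic convolutions and for solutions.

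\subsection{The noise}\label{s-noise}

Let $c_H=\Gamma(2H+1)\sin(\pi H)/(2\pi)$ and $C_H=H(1-2H)/2$. For $g\in L^2(\bR)$, set
$$\|g\|_*^2=c_H\int_\bR|\widehat g(\xi)|^2|\xi|^{1-2H}d\xi=C_H\int_{\bR^2}|g(x)-g(y)|^2|x-y|^{2H-2}dx\,dy.$$
The noise is the centered Gaussian process with $E|X(g)|^2=\int_0^\infty\|g(t,\cdot)\|_*^2dt$. We identify it with the continuous field $X(1_{(0,t]\times(0,x]})$. If $S$ is predictable, $S(s,\cdot)\in L^2(\bR)$ and $E\int_0^T\|S(s,\cdot)\|_*^2ds<\infty$, then $\int_0^t\int S\,dX$ is a continuous martingale with quadratic variation $\int_0^t\|S(s,\cdot)\|_*^2ds$. For this and for the identity above, see \cite[Section 2]{BJQ}. This is an It\^o integral against a cylindrical Wiener process, so any admissible filtration may be used.

For an interval $I$, let $\cE_I(g)$ be the part of $\|g\|_*^2$ obtained by restricting the double integral to $I\times I$.

\begin{lemma}\label{norm}
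(i) If $g$ vanishes outside a set $A$, then $\|g\|_*^2\ge c|A|^{-2\alpha}\|g\|_{L^2}^2$.

(ii) If the functions $g_j$ have disjoint supports, then $\|\sum_jg_j\|_*^2\le2\sum_j\|g_j\|_*^2$.

(iii) For any interval $I$, $\int_I|g-\bar g_I|^2\le C|I|^{2\alpha}\cE_I(g)$.
\end{lemma}

\pf For (i), keep the pairs $x\in A$, $y\notin A$, and use $\int_{A^c}|x-y|^{2H-2}dy\ge c|A|^{-2\alpha}$. For (ii), at most two of the differences $g_j(x)-g_j(y)$ are non-zero. For (iii), the left side equals $(2|I|)^{-1}\int_{I^2}|g(x)-g(y)|^2dx\,dy$. \qed

\subsection{Moment estimates}\label{s-mom}

For a random field $f$ on $\bR$ and $p\ge2$, define
\begin{gather*}
M_p(f)=\sup_x\|f(x)\|_p,\qquad n_p(f,x)=\int_\bR\|\Delta_hf(x)\|_p^2|h|^{2H-2}dh,\qquad N_p(f)^2=\sup_xn_p(f,x),\\
\tn f_p=M_p(f)+N_p(f),\qquad[f]_p=M_p(f)+\sup_{x,\,h\ne0}|h|^{-H}\|\Delta_hf(x)\|_p.
\end{gather*}
Since $H>1/4$, we have $\tn f_p\ls[f]_p$. Also $[fg]_p\ls[f]_{2p}[g]_{2p}$.

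Let $g$ be deterministic and $f$ predictable. The Burkholder--Davis--Gundy and Minkowski inequalities, together with $\Delta_h(gf)(y)=\Delta_hg(y)f(y+h)+g(y)\Delta_hf(y)$, give
\begin{align}
\Big\|\int_0^T\!\!\int gf\,dX\Big\|_p^2&\ls\Big\|\int_0^T\|g(s)f(s)\|_*^2ds\Big\|_{p/2}\nonumber\\
&\ls\int_0^T\Big(\|g(s)\|_*^2M_p(f(s))^2+\int_\bR g(s,y)^2n_p(f(s),y)\,dy\Big)ds.\label{basic}
\end{align}
We write $(G\circledast f)(t,x)=\int_0^t\int G_{t-s}(x-y)f(s,y)X(ds,dy)$.

\begin{lemma}\label{conv}
Let $Y=G\circledast f$. There is a function $J\in L^1(0,T)$ such that
\begin{align}
\tn{Y(t)}_p^2&\ls\int_0^tJ(t-s)\tn{f(s)}_p^2\,ds,\label{c1}\\
\|\Delta_hY(t,x)\|_p&\ls|h|^H\sup_{s\le t}M_p(f(s))+|h|^{1/2}\sup_{s\le t}N_p(f(s)),\label{c2}\\
\|Y(t,x)-Y(t',x)\|_p&\ls|t-t'|^{H/2}\sup_{s\le T}\tn{f(s)}_p.\label{c3}
\end{align}
For the wave equation, we also have
\begin{equation}\label{c4}
[Y(t)]_p^2\ls\int_0^t\tn{f(s)}_p^2ds,\qquad M_p(Y(t))^2\ls\int_0^t\big(M_p(f(s))^2+(t-s)N_p(f(s))^2\big)ds.
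\end{equation}
\end{lemma}

\pf By \cite[Section 3.1]{BJQ}, for $|a|<1$ and $0<h\le T$,
\begin{gather*}
\int_0^h\!\!\int|\widehat G_t|^2|\xi|^ad\xi\,dt+\int_0^T\!\!\int|\widehat G_{t+h}-\widehat G_t|^2|\xi|^ad\xi\,dt\ls h^{(1-a)/2},
\end{gather*}
and $\int_0^T\int|e^{ih\xi}-1|^2|\widehat G_t|^2|\xi|^ad\xi\,dt\ls|h|^{1-a}$ for all $h$. With $a=0$ and $a=1-2H$, these bounds and \eqref{basic} give \eqref{c2} and \eqref{c3}. Since $\int|e^{ih\xi}-1|^2|h|^{2H-2}dh=C|\xi|^{1-2H}$, we get \eqref{c1} with $J(t)=\int|\widehat G_t|^2(1+|\xi|^{2-4H})d\xi$. For the wave equation, $\|G_t\|_{L^2}^2=t/2$, $\|G_t\|_*^2=Ct^{2H}$, and $2\Delta_hG_t$ is the difference of the indicators of two intervals of length $|h|$. This gives \eqref{c4}. \qed

\begin{lemma}\label{reg}
Let $\sigma$ be Lipschitz. Every solution satisfies, for all $p\ge2$,
\begin{equation}\label{holder}
\sup_{t\le T}[u(t)]_p<\infty,\qquad\|u(t,x)-u(t',x)\|_p\ls|t-t'|^{H/2}.
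\end{equation}
\end{lemma}

\pf The function $w$ satisfies \eqref{holder}. Put $n(t,x)=n_p(u(t),x)$, extended by zero for $t<0$, and $\Gamma(t,y)=\int|\Delta_hG_t(y)|^2|h|^{2H-2}dh$. Then $\int\Gamma(t,y)dy\ls J(t)$. By \eqref{basic} and \eqref{b1}, $n\le C+C\,\Gamma\star n$, where $\star$ is convolution in space and time.

Let $\varrho_\e$ be the uniform density on $[\e,2\e]\times[-\e/2,\e/2]$. It is at most $C_\e G^2$, so $\varrho_\e\star n$ is bounded by \eqref{b2}. This function satisfies the same inequality as $n$, and Gronwall's lemma bounds it uniformly in $\e$. Letting $\e\to0$ shows that $n$ is essentially bounded. Now \eqref{c2} and \eqref{c3} give \eqref{holder}. \qed

\medskip
Conversely, \eqref{holder} implies \eqref{b1}, \eqref{b2} and $L^2(\Omega)$-continuity. We always take the continuous version of a solution. By Kolmogorov's criterion, $t\mapsto u(t)$ is continuous with values in the $1/4$-H\"older functions on any bounded interval. By the stochastic Fubini theorem, a solution of \eqref{heat} also satisfies the equation when tested against functions in $C_c^\infty(\bR)$.

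\section{Proof of Theorem \ref{main}(a)}\label{s3}

Section \ref{s-ex} reduces the existence of a strong solution to pathwise uniqueness. Uniqueness is proved in Section \ref{s-uw} for the wave equation, and in Section \ref{s-uh} for the heat equation.

\subsection{From uniqueness to existence}\label{s-ex}

\begin{proposition}\label{exist}
Let $\sigma$ be Lipschitz. Then a solution exists on some probability space. If pathwise uniqueness holds, there is a strong solution.
\end{proposition}

\pf Define $u^n=w+G\circledast f^n$, where $f^n(s,y)=\sigma(u^n((s-1/n)_+,y))$, recursively on time intervals of length $1/n$. By \eqref{c1} and Gronwall's lemma, $\sup_{n,t}\tn{u^n(t)}_p<\infty$. Thus \eqref{holder} holds uniformly in $n$, and $(u^n)$ is tight in $C([0,T]\times\bR)$.

Suppose that $(u^{n_j},u^{m_j},X)$ converges in law to $(\bar u,\bar v,\bar X)$, with $n_j,m_j\to\infty$. The filtration generated by the limit is admissible for $\bar X$, and $\bar u,\bar v$ satisfy \eqref{holder}. We check that they satisfy \eqref{mild}. Fix $(t,x)$. By \eqref{basic}, we may replace $G_{t-s}(x-y)$ by a function $g\in C_c^\infty((0,t)\times\bR)$, with an error which is small in $L^2(\Omega)$ uniformly in $n$. Next, on each square of a grid of mesh $\delta$, replace $gf^n$ by its value at the lower left corner. The resulting error $e$ satisfies
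$$\int_\bR E|\Delta_he(s,y)|^2dy\ls\min(\delta^H,|h|^{2H}),$$
so its stochastic integral tends to $0$ in $L^2(\Omega)$ as $\delta\to0$, uniformly in $n$. The same approximations apply to the limit. The remaining finite sums converge in law jointly with $(u^{n_j},u^{m_j},X)$. Hence $\bar u$ and $\bar v$ are solutions.

Under pathwise uniqueness, $\bar u=\bar v$. By the Gy\"ongy--Krylov criterion \cite[Lemma 1.1]{GK}, a sequence in a Polish space converges in probability if any two subsequences have a further joint limit in law carried by the diagonal. Thus $u^n$ converges in probability. The limit is adapted to the filtration of $X$, and it is a solution by the argument above. \qed

\medskip
In the rest of this section, $u$ and $v$ are two solutions with the same noise and initial data. We put $d=u-v$ and $f=\sigma(u)-\sigma(v)$. Since the classes $\cC^\beta$ decrease, we may assume that $\beta=\max(1,\beta_*)$. For $\sigma\in\cC^\beta$,
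$$|\sigma(z+a+b)-\sigma(z+a)-\sigma(z+b)+\sigma(z)|\ls\min(|a||b|^{\beta-1},|a|^{\beta-1}|b|).$$
Taking $z=u(x)$, $a=-d(x)$ and $b=u(y)-u(x)$, we obtain at each fixed time
\begin{equation}\label{four}
|f(y)-f(x)|\ls|d(y)-d(x)|+|d(x)|^q|u(y)-u(x)|^{\beta-q},\qquad\beta-1\le q\le1.
\end{equation}

\subsection{Uniqueness for the wave equation}\label{s-uw}

\begin{theorem}\label{uwave}
If $\beta=1/(2H)$ and $\sigma\in\cC^\beta$, then pathwise uniqueness holds for \eqref{wave}.
\end{theorem}

\pf Fix $A>T$ and $n\ge1$. Let $B_t=[-A+t,A-t]$ and let $\pi_t$ be the projection of $\bR$ onto $B_t$. Let $\tau$ be the first time at which the $1/4$-H\"older norm of $u(t)$ on $[-A,A]$, including the supremum norm, is at least $n$. Set
$$\tilde f(s,y)=1_{\{s\le\tau\}}f(s,\pi_sy),\qquad\tilde d=G\circledast\tilde f.$$
By the support property of $G$, we have $d(t,x)=\tilde d(t,x)$ on $\{t\le\tau\}$ for $x\in B_t$.

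In the same way, for $x,y\in B_t$, the increment of $u(t)-w(t)$ between $x$ and $y$ agrees on $\{t\le\tau\}$ with the terminal value of a continuous martingale. Because $1/4>\alpha$, the quadratic variation of this martingale is at most $C|x-y|^{2H}$, with $C$ deterministic. Therefore, for $\ell\ge1$,
$$P\big(t\le\tau,\ |u(t,x)-u(t,y)|>\sqrt\ell\,|x-y|^H\big)\le Ce^{-c\ell}.$$

Consider the bounded functions $y_1(t)=M_2(\tilde d(t))^2$, $y_2(t)=[\tilde d(t)]_2^2$ and $y_3(t)=\tn{\tilde f(t)}_2^2$. We have $M_2(\tilde f(t))^2\ls y_1(t)$. We apply \eqref{four} with $q=1$, and use the Cauchy--Schwarz inequality on the exceptional event. Since $2H(\beta-1)=1-2H$, there is $c_1>0$ such that
$$E|\Delta_h\tilde f(t,x)|^2\ls|h|^{2H}y_2(t)+\ell^{\beta-1}|h|^{1-2H}y_1(t)+e^{-c_1\ell}.$$
We use this for $e^{-c_1\ell}\le|h|\le1$. For smaller $|h|$ we use the bound $C|h|^{2H}$ from Lemma \ref{reg}, and for larger $|h|$ the bound $Cy_1(t)$. Integration against $|h|^{2H-2}$ gives
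$$y_3\ls y_2+\ell^\beta y_1+e^{-c_2\ell}.$$
On the other hand, by \eqref{c4},
$$y_1(t)\ls\int_0^t\big(y_1(s)+(t-s)y_3(s)\big)ds,\qquad y_2(t)\ls\int_0^ty_3(s)\,ds.$$
Write $|y|_\kappa=\sup_{t\le T}e^{-\kappa t}y(t)$. For large $\kappa$, these inequalities yield $|y_1|_\kappa\ls\kappa^{-2}|y_3|_\kappa$ and $|y_2|_\kappa\ls\kappa^{-1}|y_3|_\kappa$. Take $\kappa=C_1\ell^{\beta/2}$ with $C_1$ large and independent of $\ell$. Then $|y_3|_\kappa\ls e^{-c_2\ell}$, and hence $y_1(t)\ls\exp(C_1T\ell^{\beta/2}-c_2\ell)$. Since $\beta<2$, letting $\ell\to\infty$ gives $\tilde d=0$. Finally, let $n\to\infty$ and then $A\to\infty$. \qed

\subsection{Uniqueness for the heat equation}\label{s-uh}

\begin{theorem}\label{uheat}
If $\beta=\max(1,\frac1{2H}-\frac14)$ and $\sigma\in\cC^\beta$, then pathwise uniqueness holds for \eqref{heat}.
\end{theorem}

\pf In this case, $\gamma\in[3/4,1)$ and $\gamma>\beta-1$. Let $\rho=1/\cosh$, $D=\rho d$ and $F=\rho f$. By Lemma \ref{reg}, the norms of $D(t)$ and $F(t)$ in $W^{1/4}$ have moments of all orders, bounded in $t$. Moreover,
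$$dD=\tfrac12\big(D''-2(b_1D)'+b_2D\big)dt+F\,dX,\qquad D(0)=0,$$
where $b_1=\rho'/\rho$ and $b_2=\rho''/\rho$ are bounded, together with their derivatives. We will show that $E\|D(t)\|_{L^1}=0$.

\step1 We construct a smooth substitute for the $L^1$ norm. Fix a small $\e>0$. Let $A$ be the Fourier multiplier with symbol $1+|\e\xi|^{3/2}$, and let $\Psi_n(z)=n(|z|-1)_+^4$. For $D\in W^{-3/4}$, define
$$\Phi_n(D)=\max_{\phi\in W^{3/4}}\Big\{\langle\phi,D\rangle-\frac{\e^2}2\langle\phi,A\phi\rangle-\int\Psi_n(\phi)\Big\}.$$
The maximizer $\phi_n$ is the solution of
\begin{equation}\label{euler}
D=\e^2A\phi_n+\Psi_n'(\phi_n).
\end{equation}
The right side defines a twice continuously differentiable map from $W^{3/4}$ to $W^{-3/4}$, which is strongly monotone uniformly in $n$. Hence $D\mapsto\phi_n$ is Lipschitz, uniformly in $n$. Furthermore, $\Phi_n'(D)=\phi_n$, and $\Phi_n''(D)=(\e^2A+\Psi_n''(\phi_n))^{-1}$ is bounded, and Lipschitz on bounded sets. Applying the Lipschitz bound to $D$ and its translates gives
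\begin{equation}\label{gain}
\|\phi_n\|_{W^{7/4}}\le C_\e\|D\|_{W^{1/4}}.
\end{equation}

Let $(k_j)$ be an orthonormal basis of $W^{3/4}$ for the quadratic form $\e^2\langle k,Ak\rangle+\int\Psi_n''(\phi_n)k^2$. The sum $\sum_jk_j(x)^2$ is the squared norm of evaluation at $x$ for this form, and similarly for increments. Dropping the second term of the form and using the Fourier transform, we find
\begin{equation}\label{green}
\sum_jk_j(x)^2\ls\e^{-3},\qquad\sum_j|\Delta_hk_j(x)|^2\ls\e^{-3}\min(1,|h|/\e)^{1/2}.
\end{equation}
Since $2\alpha<1/2$, it follows that $\cT_n:=\sum_j\|Fk_j\|_*^2\le C_\e\|F\|_{W^{1/4}}^2$. In particular, the noise coefficient is Hilbert--Schmidt with values in $W^{-3/4}$.

We apply It\^o's formula in $W^{-3/4}$ to a spatial mollification of $D$, and then remove the mollification. The drift converges in $W^{-7/4}$, and the maximizers converge weakly in $W^{7/4}$ by \eqref{gain}. The noise coefficient converges in Hilbert--Schmidt norm. We obtain
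\begin{equation}\label{ito}
E\Phi_n(D(t))=\frac12E\int_0^t\cL_n\,ds,\qquad\cL_n=\langle\phi_n,D''\rangle+2\langle\phi_n',b_1D\rangle+\langle\phi_n,b_2D\rangle+\cT_n.
\end{equation}
Here $|\cL_n|\le C_\e(\|D\|_{W^{1/4}}^2+\|F\|_{W^{1/4}}^2)$. In Steps 2 to 4 we bound $\limsup_n\cL_n$ at a fixed $(\omega,s)$ for which $D,F\in W^{1/4}\cap L^1$.

\step2 We estimate the first three terms of $\cL_n$. Put $\cD_n=\e^2\langle\phi_n',A\phi_n'\rangle$ and $g_n=\e^2(A-1)\phi_n$. Comparing symbols gives
\begin{equation}\label{diss}
\|g_n\|_{L^2}^2\le\e^4\cD_n,\qquad\|\phi_n'\|_{L^2}^2\le\e^{-2}\cD_n.
\end{equation}
By \eqref{euler} and the convexity of $\Psi_n$, we have $\langle\phi_n,D''\rangle\le-\cD_n$ and
\begin{gather*}
\langle\phi_n',b_1D\rangle=\langle\phi_n',b_1g_n\rangle-\int b_1'\Big(\frac{\e^2}2\phi_n^2+\Psi_n(\phi_n)\Big),\\
\int\Big(\frac{\e^2}2\phi_n^2+\Psi_n(\phi_n)\Big)\le\langle\phi_n,D\rangle.
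\end{gather*}
Consequently,
\begin{equation}\label{drift}
\cL_n\le-(1-C\e)\cD_n+C\|\phi_n\|_{L^\infty}\|D\|_{L^1}+\cT_n.
\end{equation}
The functions $\phi_n$ are uniformly Lipschitz by \eqref{gain}, and $\int\Psi_n(\phi_n)$ is bounded. Hence $\limsup_n\|\phi_n\|_{L^\infty}\le1$.

Pass to a subsequence along which $\cL_n$ tends to its upper limit and $\phi_n\to\phi$ weakly in $W^{7/4}$. Define $\cD$ and $g$ from $\phi$ in the same way as above. Then $|\phi|\le1$, $\cD\le\liminf_n\cD_n$, and \eqref{diss} holds for $\phi$. By \eqref{euler}, $\Psi_n'(\phi_n)$ converges weakly in $W^{1/4}$ to $\mu:=D-\e^2A\phi$. After a further extraction, it converges almost everywhere. Let $U$ be the largest open set on which $\mu=0$ almost everywhere, and put $z=|D|/\e^2$. On $U$ we have $D=\e^2\phi+g$, so that
\begin{equation}\label{coerc}
\int_U(z-1)_+^2\le\cD,\qquad\int_Uz^2\le4\cD+4\int_\bR\min(z,1)^2.
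\end{equation}

\step3 We show that only $U$ contributes to the limit of $\cT_n$. We claim that $\sum_jk_j(x)^2\to0$ for $x\notin U$. Indeed, let $k^{(n)}$ maximize $k(x)$ over the unit ball of the $n$-th quadratic form. This sequence is bounded in $W^{3/4}$, so every subsequence has a further subsequence which converges locally uniformly to a continuous function $k$. Now
$$\Psi_n''(\phi_n)=cn^{1/3}|\Psi_n'(\phi_n)|^{2/3}\longrightarrow\infty\quad\mbox{a.e. on }\{\mu\ne0\}.$$
By Fatou's lemma, $k=0$ almost everywhere on $\{\mu\ne0\}$. By continuity, $k=0$ outside $U$. This proves the claim.

Let $y=x+h$. By the claim and \eqref{green}, the upper limit of $\sum_j|F(x)k_j(x)-F(y)k_j(y)|^2$ is at most a constant times
$$\e^{-3}\Big(1_U(x)1_U(y)|F(x)-F(y)|^2+\big(1_U(x)F(x)^2+1_U(y)F(y)^2\big)\min(1,|h|/\e)^{1/2}\Big).$$
The same expression without the indicators dominates the sum for all $n$. Since $|F|\ls|D|$, Fatou's lemma gives
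\begin{equation}\label{trace}
\limsup_n\cT_n\ls\e^{-3}\iint_{x,x+h\in U,\ |h|\le\e}|\Delta_hF(x)|^2|h|^{2H-2}dx\,dh+\e^{2H}\int_Uz^2.
\end{equation}

\step4 We estimate the double integral in \eqref{trace}. By \eqref{four}, for $|h|\le1$,
$$|\Delta_hF(x)|\ls|\Delta_hD(x)|+|h||D(x)|+\rho(x)|d(x)|^q|\Delta_hu(x)|^{\beta-q}.$$
The second term contributes at most $C\e^{2H}\int_Uz^2$ to \eqref{trace}. In the first term we may replace $D$ by $\e^2A\phi$. Its contribution is then at most
$$C\e^{1-2\alpha}\int\min(|\e\xi|^2,|\e\xi|^{2\alpha})(1+|\e\xi|^{3/2})^2|\widehat\phi|^2d\xi\ls\e^{2H}\cD,$$
because $2\alpha+3/2\le2$.

For the third term, fix $\beta-1<q_1<\gamma<q_2<1$ and let $r=\e^2/\rho(x)$, so that $|d(x)|=rz$. We take $q=q_1$ when $|h|^H\le r$, and $q=q_2$ otherwise. Define
\begin{align*}
S(x)={}&r^{2q_1-2\gamma}\int_{|h|^H\le r}|\Delta_hu(x)|^{2\beta-2q_1}|h|^{2H-2}dh\\
&+r^{2q_2-2\gamma}\int_{|h|^H>r}|\Delta_hu(x)|^{2\beta-2q_2}|h|^{2H-2}dh.
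\end{align*}
Note that $H(2\beta-2q)+2H-1=2H(\gamma-q)$. By Lemma \ref{reg}, all moments of $S(x)$ are therefore bounded uniformly in $\e,s,x$. The contribution of the third term is at most
$$C\e^{4\gamma-3}\int_U\rho^{2-2\gamma}S\,(z^{2q_1}+z^{2q_2}).$$
We now use $\gamma\ge3/4$. Combining these bounds with \eqref{drift} and \eqref{coerc}, we obtain for small $\e$
\begin{equation}\label{gen}
\limsup_n\cL_n\le C\|D\|_{L^1}+C\e^{2H}\int_\bR\min(z,1)^2+\int_\bR\Lambda_\e,
\end{equation}
where $\Lambda_\e=\big(C\rho^{2-2\gamma}S(z^{2q_1}+z^{2q_2})-\frac12(z-1)_+^2\big)_+$.

\step5 We let $\e\to0$. First,
$$E\int\min(z,1)^2\ls\int\min(\rho^2\e^{-4},1)\ls\log(1/\e).$$
Next, $\Lambda_\e(s,x)\to0$ in probability. Indeed, it vanishes if $d(s,x)=0$; otherwise $z\to\infty$, while $S$ is tight and $q_2<1$. Young's inequality gives $\Lambda_\e\ls S'+S'^{1/(1-q_2)}$ with $S'=\rho^{2-2\gamma}S$, so $\|\Lambda_\e(s,x)\|_2\ls\rho(x)^{2-2\gamma}$. It follows that $E\int_0^T\int\Lambda_\e\to0$.

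For $\phi\in C_c^\infty(\bR)$ with $|\phi|\le1$, we have $\Phi_n(D)\ge\langle\phi,D\rangle-\frac{\e^2}2\langle\phi,A\phi\rangle$. Hence $\liminf_{\e\to0}\inf_n\Phi_n(D)\ge\|D\|_{L^1}$. Fatou's lemma, \eqref{ito} and \eqref{gen} now give
$$E\|D(t)\|_{L^1}\le C\int_0^tE\|D(s)\|_{L^1}ds.$$
By Gronwall's lemma, $D=0$. \qed

\medskip
Part (a) of Theorem \ref{main} follows from Proposition \ref{exist}, Theorems \ref{uwave} and \ref{uheat}, and Lemma \ref{reg}.

\section{Proof of Theorem \ref{main}(b)}\label{s4}

By Proposition \ref{exist}, it is enough to rule out strong solutions. Increasing $\beta$ if necessary, we assume that $1<\beta<\beta_*$. In Section \ref{s-coup} we show that a strong solution is stable under small perturbations of the noise. In Sections \ref{s-nw} and \ref{s-nh} we construct coefficients for which this stability is impossible.

\subsection{Preliminary results}\label{s-coup}

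Let $\sigma$ be bounded and Lipschitz, and suppose that $u$ is a strong solution. Let $X'$ be an independent copy of $X$, let $0<\theta<1$, and put $\varrho=\sqrt{1-\theta^2}$. The noise $X^\theta=\varrho X+\theta X'$ has the law of $X$. Since $u$ is a measurable function of $X$, we may define $v$ to be the same function of $X^\theta$. Then $v$ is a solution driven by $X^\theta$. We work in the filtration generated by $(X,X')$, and set
$$d=u-v,\qquad F=(F_1,F_2)=\big(\sigma(u)-\varrho\sigma(v),\,-\theta\sigma(v)\big),$$
$$\cM(g)=\iint gF_1\,dX+\iint gF_2\,dX'.$$
The corresponding martingale has quadratic variation $\int\|gF\|_*^2ds$, and
$$d(t,x)=\cM\big(1_{[0,t]}G_{t-\cdot}(x-\cdot)\big).$$
The results of Section \ref{s2} apply to $\bR^2$-valued coefficients such as $F$.

\begin{lemma}\label{stable}
As $\theta\to0$, $E|d(t,x)|^2\to0$ for each $(t,x)$. Moreover, $E\int_0^T\|gF\|_*^2ds\to0$ for every deterministic $g$ with $\int_0^T(\|g\|_*^2+\|g\|_{L^2}^2)ds<\infty$.
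\end{lemma}

\pf If $u_n$ is the $n$-th Wiener chaos component of $u(t,x)$, then $E|d(t,x)|^2=2\sum_n(1-\varrho^n)Eu_n^2\to0$. Thus $F(s,y)\to0$ in $L^2(\Omega)$. Since $[F(s)]_2$ is bounded uniformly in $s$ and $\theta$, the second claim follows by dominated convergence in the double integral defining $\|\cdot\|_*$. \qed

\subsection{The wave equation}\label{s-nw}

Here $0<\gamma<1$. We take $u_0=0$ and $v_0=1$, so that $w(t,x)=t$. Let $\kappa>0$ be sufficiently small in terms of $H$ and $\beta$. For $k\ge1$, set
$$\la_k=\exp\big((1+\kappa)^k\big),\qquad t_k=10^{-k},\qquad\e_k=\la_k^{-\kappa},\qquad\delta_k=\la_k^{-\beta}(\la_k\e_k)^{\alpha/H}.$$
Choose smooth functions $\psi,\chi$ with values in $[0,1]$ as follows. The function $\psi$ is supported in $[1,8]$, equals $1$ on $[7/2,7]$, and has a positive derivative on $(1,7/2)$. The function $\chi$ is supported in $[9/2,13/2]$ and equals $1$ on $[19/4,25/4]$. Define
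\begin{equation}\label{sigw}
\sigma=\sum_{k\ge1}(b_k+g_k),\qquad b_k(z)=\e_k\psi(z/t_k),\qquad g_k(z)=\la_k^{-\beta}\chi(z/t_k)\sin(\la_kz).
\end{equation}
The terms $b_k+g_k$ have disjoint supports and are bounded in $\cC^\beta$, so $\sigma\in\cC^\beta$.

\begin{theorem}\label{nwave}
With these data, \eqref{wave} has no strong solution for any $T>0$.
\end{theorem}

The solution stays close to $t$, so the terms of \eqref{sigw} act one after another. The slope of $b_k$ turns a small difference between $u$ and $v$ into a rough travelling wave. This wave makes the phases $\la_ku$ and $\la_kv$ decorrelate, and $g_k$ then creates a larger difference.

\medskip
\pf Suppose that $u$ is a strong solution. Fix a large $K$ and use the construction of Section \ref{s-coup} with $\theta=\delta_{K+1}$. Put $T_k=9t_k$, and consider only those $k\le K+1$ for which $T_k\le T$.

We write $A\lap B$ if, for each $a>0$, $A\le C\la_k^aB$, where $C$ may depend on $a$ and on the moment exponent, but not on $k$, $K$ or the space and time variables. For example, $t_k^{-1}\lap1$. A field is {\em negligible} if its norm $[\cdot]_p$ is $\lap\la_k^{-n}$ for all $n$ and $p$.

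\step1 We begin with upper bounds for $t\le T_k$. We have $\tn{\sigma(u(s))}_p\ls|\sigma(s)|+[u(s)-s]_p$. Hence, by \eqref{c4} and Gronwall's lemma,
\begin{equation}\label{w1}
[u(t)-t]_p+[v(t)-t]_p\ls\e_k.
\end{equation}
In particular, $P(|u(t,x)-t|>t_k/20)\ls(\e_k/t_k)^n$ for all $n$. Consequently, if a function $g$ has Lipschitz constant $\ls1$ and vanishes within distance $t_k/20$ of $t$, then $g(u(t))$ and $g(v(t))$ are negligible. We will use this repeatedly. It shows, for instance, that the terms of \eqref{sigw} with index less than $k$ are negligible for $t\le T_k$, and that only $b_k+g_k$ matters for $T_{k+1}\le t\le T_k$.

For $j\ge k$, \eqref{w1} gives $\|\Delta_hg_j(u)\|_p\ls\la_j^{-\beta}\min(1,\la_j\e_k|h|^H)$. Therefore
$$\sum_{j\ge k}\tn{g_j(u(t))}_p\ls\sum_{j\ge k}\la_j^{-\beta}(\la_j\e_k)^{\alpha/H}\ls\delta_k,$$
and likewise for $v$. The first two derivatives of $b=\sum_{j\ge k}b_j$ are $\lap\e_k$. Writing $b(u)-b(v)=d\int_0^1b'(v+rd)dr$, we get $[b(u)-b(v)]_p\lap\e_k[d]_{2p}$. Since $\theta\le\delta_k$, it follows from \eqref{c4} that
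$$\sup_{t\le T_k}[d(t)]_p\ls\sup_{t\le T_k}\tn{F(t)}_p\lap\e_k\sup_{t\le T_k}[d(t)]_{2p}+\delta_k.$$
All these norms are bounded. Iterating a fixed finite number of times, we obtain
\begin{equation}\label{w2}
[d(t)]_p+\tn{F(t)}_p\lap\delta_k,\qquad t\le T_k.
\end{equation}

\step2 We formulate the property which will be propagated. Let $J_k=[5t_k,6t_k]$ and
$$Y_k(q)=\cM\big(1_{\{s\le T_k,\ 5t_k<s+(-1)^ky\le q\}}\big),\qquad q\in J_k.$$
By \eqref{basic} and \eqref{w2},
\begin{equation}\label{w3}
\|Y_k(q)-Y_k(q')\|_p\lap\delta_k|q-q'|^H.
\end{equation}
We take a continuous version of $Y_k$. Let $\cG_{K+1}=\Omega$ and, for $k\le K$,
$$\cG_k=\Big\{\inf_{a\in\bR}\int_{J_k}|Y_k(q)-a|^2dq\ge\delta_k^2\la_k^{-\kappa/8}\Big\}\in\cF_{T_k}.$$
Define $\eta>0$ by $\big(11+\frac{15}{4H-1}\big)\eta=\kappa/8$. We will prove that
\begin{equation}\label{claim}
P(\cG_{k+1}\setminus\cG_k)\le\la_k^{-\eta/2},\qquad k_0\le k\le K,
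\end{equation}
with $k_0$ independent of $K$. After increasing $k_0$, this gives $P(\cG_{k_0})\ge1/2$ for all $K\ge k_0$. But $E\int_{J_{k_0}}Y_{k_0}^2\to0$ as $K\to\infty$, by Lemma \ref{stable}. This contradiction will prove the theorem.

Fix a large $k\le K$. By reflection, we may assume that $k$ is even. We abbreviate $\la=\la_k$, $\e=\e_k$ and $\cG=\cG_{k+1}$. For $t\in J_k$, let $I(t)=\{x:t+x\in J_k\}$.

\step3 We approximate the increments of $d$ by conditionally Gaussian variables. For $T_{k+1}\le t\le T_k$, let
$$D(t,x)=\cM\big(1_{[0,T_{k+1}]}G_{t-\cdot}(x-\cdot)\big).$$
This field is $\cF_{T_{k+1}}$-measurable, and $[D(t)]_p\lap\delta_{k+1}$ by \eqref{w2}. Put
$$F^0(s)=\big(b_k'(s)D(s,\cdot),\,-\theta b_k(s)\big).$$

On $[T_{k+1},4t_k]$, the terms involving $g_k$ are negligible. Since $\theta\le\delta_{k+1}$, the argument of Step 1 gives
$$\sup[d-D]_p\lap\e\sup[d]_{2p}+\e\delta_{k+1},$$
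with suprema over this interval. By iteration, $[d]_p\lap\delta_{k+1}$ and $[d-D]_p\lap\e\delta_{k+1}$ there. We also have
$$b_k(u)-b_k(v)-b_k'(s)D=d\int_0^1\big(b_k'(v+rd)-b_k'(s)\big)dr+b_k'(s)(d-D).$$
Using \eqref{w1} and $1-\varrho\le\theta^2$, we conclude that $\tn{F-F^0}_p\lap\e^2\delta_{k+1}$ on $[T_{k+1},4t_k]$.

On $[4t_k,6t_k]$, we have $\sigma(u)=\e+g_k(u)$ up to a negligible field, and likewise for $v$. Hence, on this interval,
$$M_p(F-F^0)\lap\la^{-\beta}+\theta^2\lap\e^2\delta_{k+1},\qquad N_p(F-F^0)\lap\delta_k,$$
because $\beta>\gamma$ and $\kappa$ is small.

Let $t\in J_k$ and $h>0$. By \eqref{c2}, we can now write
\begin{equation}\label{w4}
\Delta_hd(t,x)=\Delta_hD(t,x)+\Gamma+R,\qquad\|R\|_2\lap\e^2\delta_{k+1}h^H+\delta_kh^{1/2}.
\end{equation}
Here $\Gamma$ is the integral of $\Delta_hG_{t-s}(x-y)F^0(s,y)$ over $s\in[T_{k+1},t]$ against $(X,X')$. Given $\cF_{T_{k+1}}$, it is a centered Gaussian variable. We claim that, on $\cG$ and for $x,x+h\in I(t)$,
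\begin{equation}\label{w5}
E[\Gamma^2\,|\,\cF_{T_{k+1}}]\ge c\la^{-\kappa/4}\e^2\delta_{k+1}^2h^{2H}.
\end{equation}

For $k=K$, this follows from the second component of $F^0$, since $\theta=\delta_{k+1}$. Let $k<K$ and $q\in J_k$. Along the characteristic $s+y=q$, the definition of $G$ shows that
$$D(s,q-s)=a(q)+\tfrac12Y_{k+1}(2s-q)\quad\mbox{when }2s-q\in J_{k+1},$$
where $a(q)$ does not depend on $s$. These times $s$ lie in $[2.75t_k,3.3t_k]$, where $b_k'\ge c\e$. The function $y\mapsto\Delta_hG_{t-s}(x-y)$ is supported on a set of measure $2h$, and equals $1/2$ when $t+x<s+y<t+x+h$. By Lemma \ref{norm}(i), the conditional variance is at least
$$ch^{-2\alpha}\int_{t+x}^{t+x+h}\int_{2s-q\in J_{k+1}}b_k'(s)^2D(s,q-s)^2ds\,dq.$$
The definition of $\cG$ now gives \eqref{w5}.

\step4 We show that the phases oscillate. Define $r_1$ by $\la\e\delta_{k+1}r_1^H=\la^{\kappa/2}$. Then $r_1=\la^{-(1-\gamma)/H+O(\kappa)}$. For $h\le r_1$ and small $\kappa$, \eqref{w4} gives
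$$\la\|R\|_2\lap\la^{-\kappa/2}+\la^{O(\kappa)}r_1^\alpha\lap\la^{-\kappa/2}.$$
By \eqref{w5},
$$\big|E[1_\cG e^{i\la\Delta_hd(t,x)}]\big|\lap\exp\big(-c\la^{3\kappa/4}(h/r_1)^{2H}\big)+\la^{-\kappa/2}.$$
Expanding the square, we deduce that for every interval $A\subset I(t)$ with length in $[r_1/2,r_1]$,
\begin{equation}\label{w6}
E\Big[1_\cG\Big|\frac1{|A|}\int_Ae^{i\la d(t,x)}dx\Big|^2\Big]\lap\la^{-\kappa/2}.
\end{equation}

Next, define $r_2$ by $\la\e r_2^H=\la^\eta$, and let $U$ be one of $u,v,2u,2v,u+v$. On $[4t_k,6t_k]$ we have $\tn{\sigma(u)-\e}_2\lap\delta_k$, and likewise for $v$. So, for $t\in J_k$ and $0<h\le r_2$, the increment $\Delta_hU(t,x)$ is the sum of three terms: an $\cF_{4t_k}$-measurable variable; a Gaussian variable independent of $\cF_{4t_k}$, with variance at least $ct_k\e^2h^{2H}$; and a remainder with $L^2(\Omega)$ norm $\lap\delta_kh^H$. As above, for every interval $A$ with length in $[r_2/2,r_2]$,
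\begin{equation}\label{w7}
E\Big|\frac1{|A|}\int_Ae^{i\la U(t,x)}dx\Big|^2\lap\la^{-\eta/H}+\delta_k\la^{\kappa+\eta}\lap\la^{-2\eta}.
\end{equation}

\step5 We bound the quadratic variation from below. Divide $J_k$ into $n=\lceil\la^{5\eta/(4H-1)}\rceil$ equal intervals, and let $I_j(s)$ be the $j$-th one translated by $-s$. For small $\kappa$, these intervals are much longer than $r_1$ and $r_2$. The increment of $Y_k$ over the $j$-th interval is the value at time $T_k$ of a martingale $m_j$, with total quadratic variation
$$V_j=\int_0^{T_k}\|1_{I_j(s)}F(s)\|_*^2ds.$$
For $t\in J_k$, we have $F_1=\la^{-\beta}S+e$, where $S=\sin\la u-\sin\la v$ and $\tn e_2\lap\delta_k^2$. Divide each $I_j(t)$ into intervals $A$ with lengths in $[r_2/2,r_2]$, and put
$$\Sigma=\int_{J_k}\sum_A\int_A|S-\bar S_A|^2dx\,dt.$$
By Lemma \ref{norm}(iii),
$$\sum_jV_j\ge c\la^{-2\beta}r_2^{-2\alpha}\,\Sigma-\sum_j\int_{J_k}\|1_{I_j(t)}e(t)\|_*^2dt.$$
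Here $\la^{-2\beta}r_2^{-2\alpha}=\delta_k^2\la^{-2\eta\alpha/H}$, and the last sum has expectation $\lap n\delta_k^4$. Moreover,
$$S^2=1-\cos\la d+\cos\la(u+v)-\tfrac12(\cos2\la u+\cos2\la v).$$
We apply \eqref{w6} to a partition of $I(t)$ at scale $r_1$, and \eqref{w7} to the other cosines and to $\bar S_A$. This gives $E[1_\cG|\Sigma-t_k^2|]\lap\la^{-\eta}$. Since $\alpha<H$, Markov's inequality shows that, for large $k$,
\begin{equation}\label{w8}
P\Big(\cG\cap\Big\{\sum_jV_j<2\delta_k^2\la^{-2\eta}\Big\}\Big)\lap\la^{-\eta}.
\end{equation}

\step6 We prove \eqref{claim}. By \eqref{basic} and \eqref{w2}, $\|V_j\|_2\lap\delta_k^2n^{-2H}$. It\^o's formula, Lemma \ref{norm}(ii) and the Burkholder--Davis--Gundy inequality give
$$E\Big|\sum_j\big(m_j(T_k)^2-V_j\big)\Big|^2\le8\sum_jE\big[V_j\sup_sm_j(s)^2\big]\ls\sum_jEV_j^2\lap\delta_k^4n^{1-4H}\le\delta_k^4\la^{-5\eta}.$$
Combining this with \eqref{w8}, we see that on $\cG$, outside an event of probability $\lap\la^{-\eta}$, some increment of $Y_k$ is at least $\delta_k\la^{-\eta}n^{-1/2}$ in absolute value. By \eqref{w3} and Kolmogorov's criterion, outside another such event, the $1/4$-H\"older constant of $Y_k$ is at most $\delta_k\la^\eta$. Then, for every $a\in\bR$, we have $|Y_k-a|\ge\frac14\delta_k\la^{-\eta}n^{-1/2}$ on an interval of length $c\la^{-8\eta}n^{-2}$. Hence
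$$\inf_a\int_{J_k}|Y_k-a|^2\ge c\,\delta_k^2\la^{-10\eta}n^{-3}\ge\delta_k^2\la^{-\kappa/8}$$
for large $k$, by the choice of $\eta$. This proves \eqref{claim}. \qed

\subsection{The heat equation}\label{s-nh}

Here $H<2/5$, $1<\beta<7/4$ and $\gamma<3/4$. We take $u_0=0$ and
\begin{equation}\label{sigh}
\sigma(z)=3+\sin z+c_0\sum_{j\ge1}2^{-j\beta}\sin(2^jz).
\end{equation}
This function belongs to $\cC^\beta$. We choose $c_0>0$ so small that $1\le\sigma\le5$ on $\bR$ and $1/4\le\sigma'\le2$ on $[-1,1]$.

\begin{theorem}\label{nheat}
With these data, \eqref{heat} has no strong solution for any $T>0$.
\end{theorem}

Suppose that $u$ is a strong solution, and keep the notation of Section \ref{s-coup}. Choose $t_0\in(0,T/2]$ such that
\begin{equation}\label{t0}
P\Big(\sup_{[0,2t_0]\times[0,1]}|u|\ge1\Big)\le\frac18.
\end{equation}
The next lemma says that a non-zero difference $d$ generates quadratic variation. It is the only place where we use $\gamma<3/4$.

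\begin{lemma}\label{energy}
There exist $\eta\in(0,1/5)$ and $R_*>0$ with the following property. Let $I$ be an interval of length $R\le R_*$, let $\theta\le R^{3/2}$ and let $t\in[t_0,2t_0]$. With probability at least $1-R^{10}$, the following implication holds at time $t$:
\begin{equation}\label{impl}
\inf_I|d|\le12R^2\quad\Longrightarrow\quad\int_{I/2}|d|\le R^{3+\eta}+R^{2\eta-1}\cE_I(F).
\end{equation}
\end{lemma}

\pf Since $H\beta<\frac12-\frac H4$ and $H>1/4$, we can choose $\nu$ with $H\beta<\nu<\min(\frac12,H(2-H))$. Let $\e$ and $\eta$ be small, and work on the event of Lemma \ref{local}. Assume that $\inf_I|d|\le12R^2$. By part (ii) of that lemma, $|d|\le2R^\nu$ on $I$.

Take $x$ in the closure of $I/2$ with $a:=|d(x)|\ge R^{2+\eta}$. Set
$$h=a^{1/(H+2\e)},\qquad h'=a^{1/(H-2\e)},\qquad J=[x-h,x+h].$$
For small $R$, we have $R^{10}\le h'\le h/2\le R/10$, so $J\subset I$. Since $\theta\le a^{3/(4+2\eta)}$, $\beta<7/4$ and $\nu>H\beta$,
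$$\sup_J|d-d(x)|\le(a+\theta)h^{H-\e}+h^\nu=o(a^\beta).$$
Here and below, $o(\cdot)$ is uniform as $R\to0$. Let $g(z)=\sigma(z)-\sigma(z-d(x))$, which has Lipschitz constant at most $Ca^{\beta-1}$. The oscillation of $(1-\varrho)\sigma(v)$ on $J$ is at most $C\theta^2h^{H-\e}=o(a^\beta)$. Therefore $F_1-g(u)$ has oscillation $o(a^\beta)$ on $J$.

By Lemma \ref{local}(iii), the range of $u$ on $[x,x+h/2]$ is an interval of length at least $(h/2)^{H+\e}$, which is much larger than $a$. Lemma \ref{weier} gives two points $y_1,y_2\in[x,x+h/2]$ such that $|g(u(y_1))-g(u(y_2))|\ge ca^\beta$. Within distance $h'$ of either point, $u$ varies by at most $h'^{H-\e}=o(a)$. Hence $|F_1(y)-F_1(y')|\ge ca^\beta/2$ whenever $|y-y_1|\le h'$ and $|y'-y_2|\le h'$. It follows that
$$\cE_J(F)\ge ca^{2\beta}h'^2h^{2H-2}=c\,h\,a^{2\gamma+O(\e)}.$$
Since $2\gamma<3/2$ and $R^{2+\eta}\le a\le1$, the right side is at least $haR^{1-3\eta}$ when $\e$, $\eta$ and $R$ are small. Also $|d|\le2a$ on $J$, so $\int_J|d|\le4R^{3\eta-1}\cE_J(F)$.

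The compact set of such points $x$ can be covered by finitely many of the intervals $J$, with no point in more than two of them. On the rest of $I/2$ we have $|d|<R^{2+\eta}$. Summing proves \eqref{impl}. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{nheat}:} We choose three parameters in the following order: a large constant $\Lambda$, a large multiple $L$ of $4$, and a small $R_0>0$. The constants $c,C,C_0$ below depend on none of them. For $k\ge0$, let
$$R_k=R_0L^{-k},\qquad\mu_k=R_k^3,\qquad\pi_k=R_k^{1-\eta},\qquad e_k=\pi_k\mu_k/L.$$
Fix a large $K$, and define $\theta$ by $\theta^2R_K^{2H}=e_K$. For $k\le K$ we then have $\theta^2R_k^{2H}\le e_k$ and $\theta\le R_k^{3/2}$.

\step1 We construct a Lyapunov function. Consider the following tree of intervals. The root, at level $0$, is $I_0=(0,R_0)$. An interval $I$ at level $k<K$ has length $R_k$, and its children are the $L/4$ intervals of length $R_{k+1}$ which divide $I/4$. Sums over $J$ below run over the children of $I$; they are empty at level $K$.

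By translating and rescaling one fixed smooth function, choose $0\le\varphi_I\le1$ which is supported in $I/2$ and equal to $1$ on $I/4$. Put $m_I=\langle d,\varphi_I\rangle$. This is a semimartingale, whose drift and rate of quadratic variation are
$$\ell_I=\tfrac12\langle d,\varphi_I''\rangle,\qquad Q_I=\|\varphi_IF\|_*^2.$$
Write $\cE_I=\cE_I(F)$. Then $\sum_J\cE_J\le\min(\cE_I,Q_I)$.

Let $\chi$ be smooth, with $1_{[-1,1]}\le\chi\le1_{[-2,2]}$. Let $\zeta$ be smooth on $[0,\infty)$, with $\zeta(z)=z$ on $[0,1]$, $0\le\zeta'\le1$, and $\zeta'=0$ on $[2,\infty)$. Set
$$\Theta(y,z)=\sqrt{1+y^2}-1+\Lambda^{-1}\chi(y)\zeta(z).$$
Starting from level $K$, define for each $I$ at level $k$
$$V_I=\mu_{k+1}\Theta(y_I,z_I),\qquad y_I=\frac{m_I}{\mu_{k+1}},\qquad z_I=\frac1{\mu_{k+1}}\sum_JV_J.$$
For large $\Lambda$, we have $|\Theta_y|\le2$, $0\le\Theta_z\le1/\Lambda$, and
\begin{equation}\label{size}
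V_I\ge0,\qquad\big|V_I-|m_I|\big|\le\mu_{k+1}.
\end{equation}
Call $I$ {\em small} if $|m_I|\le3\mu_k$. If $z_I\le2$, then all children of $I$ are small, by \eqref{size}. If $z_I>2$, then all derivatives of $\Theta$ involving $z$ vanish at $(y_I,z_I)$.

By It\^o's formula, $V_I$ is a semimartingale. Its martingale part has integrand $g_IF$, where $g_I=\Theta_y\varphi_I+\Theta_z\sum_Jg_J$ is supported in $I$. Put $q_I=\|g_IF\|_*^2$, and let $b_I$ be the drift of $V_I$. Then
\begin{gather}
b_I=\Theta_y\ell_I+\Theta_z\sum_Jb_J+\Pi_I,\label{bI}\\
\Pi_I=\frac1{2\mu_{k+1}}\Big(\Theta_{yy}Q_I+2\Theta_{yz}\Big\langle\varphi_IF,\sum_Jg_JF\Big\rangle_*+\Theta_{zz}\Big\|\sum_Jg_JF\Big\|_*^2\Big).\nonumber
\end{gather}
Let $\tau$ be the first time at which $\sup_{I_0}\max(|u|,|v|)\ge1$ or $|m_{I_0}|\ge3\mu_0$. In Steps 2 and 3, we fix a time $t\in[t_0,2t_0]$ with $t<\tau$.

\step2 We prove that every small interval $I$ at level $k$ satisfies
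\begin{equation}\label{qv}
Q_I\le C_0(\cE_I+e_k),\qquad q_I\le16C_0(\cE_I+e_k).
\end{equation}
Splitting the double integral which defines $Q_I$, we get $Q_I\ls\cE_I+R_k^{-2\alpha}\int_I|F|^2$. Since $|u|,|v|\le1$ on $I$, we can write $d=a\,(F_1-(1-\varrho)\sigma(v))$ with a function $a$ taking values in $[1/2,4]$. Integrating against $\varphi_I$ and using $|m_I|\le3R_k^3$, we see that the mean $\bar F_1$ of $F_1$ on $I$ satisfies
$$|\bar F_1|\ls R_k^2+\theta^2+R_k^{-1}\int_I|F_1-\bar F_1|.$$
By Lemma \ref{norm}(iii) and $|F_2|\le5\theta$, it follows that $Q_I\ls\cE_I+R_k^{2H}(R_k^4+\theta^2)$. For small $R_0$, this gives the first bound in \eqref{qv}.

The second bound follows by induction from level $K$. Indeed, Lemma \ref{norm}(ii) gives
$$q_I\le8Q_I+4\Lambda^{-2}1_{\{z_I\le2\}}\sum_Jq_J,$$
and we have $\sum_J(\cE_J+e_{k+1})\le\cE_I+e_k$.

\step3 Call an interval {\em bad} if \eqref{impl} fails for it. Let $B_I$ be the sum of $|I'|^{-2}$ over all bad intervals $I'\subset I$ in the tree, including $I$ itself. We prove, by induction from level $K$, that every small interval $I$ at level $k$ satisfies
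\begin{equation}\label{key}
b_I+\cE_I/\mu_k\ge\pi_k-B_I.
\end{equation}

If $|y_I|>2$, then $\Pi_I\ge0$ and $\Theta_z=0$. If $|y_I|\le2$, then $\Theta_{yy}\ge5^{-3/2}-C/\Lambda$, while $|\Theta_{yz}|+|\Theta_{zz}|\le C/\Lambda$. When $z_I\le2$, Lemma \ref{norm}(ii) and \eqref{qv} give
$$\Big\|\sum_Jg_JF\Big\|_*^2\le32C_0(Q_I+\pi_{k+1}\mu_{k+1}).$$
Thus, for large $\Lambda$, we have in all cases
\begin{equation}\label{Pi}
\Pi_I\ge1_{\{|y_I|\le2\}}\frac{Q_I}{30\mu_{k+1}}-\pi_k\ge\Theta_z\sum_J\frac{\cE_J}{\mu_{k+1}}-\pi_k.
\end{equation}
For $k<K$, we insert this and the induction hypothesis in \eqref{bI}. Since $L\pi_{k+1}=L^\eta\pi_k$, we obtain
\begin{equation}\label{rec}
b_I\ge-2|\ell_I|-\pi_k+P_I-\sum_JB_J,\qquad P_I=\tfrac14\Theta_zL^\eta\pi_k.
\end{equation}
For $k=K$, the first inequality in \eqref{Pi} gives \eqref{rec} with $P_I=1_{\{|y_I|\le2\}}Q_I/(30\mu_{K+1})$. In both cases $P_I\ge0$.

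If $I$ is bad, we use $|d|\le2$ to get $|\ell_I|\le C/R_k$. Then \eqref{rec} implies \eqref{key}, provided that $R_0$ is small. Suppose now that $I$ is not bad. As $I$ is small and $\int\varphi_I\ge R_k/4$, the hypothesis of \eqref{impl} holds. Therefore, for small $R_0$,
$$2|\ell_I|\le CR_k^{-2}\int_{I/2}|d|\le\pi_k+\frac{\cE_I}{2\mu_k}.$$
In view of \eqref{rec}, it remains to show that $P_I+\cE_I/(2\mu_k)\ge3\pi_k$. There are two cases.

First, let $|y_I|\le1$ and $z_I\le1$. For $k<K$ we have $\Theta_z=1/\Lambda$, so $P_I\ge3\pi_k$ when $L$ is large. For $k=K$, Lemma \ref{norm}(i) and $\sigma\ge1$ give $Q_I\ge c\theta^2R_K^{2H}=ce_K$. Hence $P_I\ge cL^2\pi_K\ge3\pi_K$ when $L$ is large.

Second, let $|y_I|>1$ or $z_I>1$. In the latter case, \eqref{size} gives $\sum_J|m_J|\ge\mu_{k+1}/2$. In both cases, $\int_{I/2}|d|\ge\mu_k/(2L^3)$. By \eqref{impl}, for small $R_0$,
$$\cE_I/\mu_k\ge R_k^{1-2\eta}/(4L^3)\ge6\pi_k.$$
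This completes the proof of \eqref{key}.

\step4 We let $K\to\infty$, so that $\theta\to0$, keeping $\Lambda,L,R_0$ fixed. By Lemma \ref{stable} and Doob's inequality, $E\int_0^T\cE_{I_0}dt\to0$ and $\sup_{t\le T}|m_{I_0}|\to0$ in probability. Since $v$ has the law of $u$, \eqref{t0} shows that $P(\tau>2t_0)\ge1/2$ for large $K$. By Lemma \ref{energy}, for $t\in[t_0,2t_0]$,
$$EB_{I_0}\le\sum_{k\ge0}L^kR_k^8\le2R_0^8.$$
Up to time $\tau$, the root is small and $0\le V_{I_0}\le4\mu_0$. We integrate \eqref{key} from $t_0\wedge\tau$ to $2t_0\wedge\tau$, take expectations, and let $K\to\infty$. The result is
$$4R_0^3\ge\tfrac12t_0R_0^{1-\eta}-2t_0R_0^8.$$
This is false when $R_0$ is small. \qed

\medskip
Part (b) of Theorem \ref{main} follows from Theorems \ref{nwave} and \ref{nheat} and Proposition \ref{exist}.

\appendix

\section{Local behaviour of the heat equation}\label{appA}

We keep the setting of Section \ref{s-nh}. The first step below is a local linearization estimate of a familiar type; see \cite{QTWX} for results of this kind with rough noise.

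\begin{lemma}\label{local}
Let $H<\nu<\min(\frac12,H(2-H))$ and let $\e>0$ be small. For all sufficiently small $R$, uniformly in $\theta\in(0,1)$, in $t\in[t_0,2t_0]$ and in the interval $I$ of length $R$, the following holds with probability at least $1-R^{10}$. At time $t$, for all $h\in[R^{10},R]$ and all $x,y\in I$ with $|x-y|\le h$:

(i) $|u(y)-u(x)|+|v(y)-v(x)|\le h^{H-\e}$;

(ii) $|d(y)-d(x)|\le(|d(x)|+\theta)h^{H-\e}+h^\nu$;

(iii) the oscillation of $u$ on any subinterval of $I$ of length $h$ is at least $h^{H+\e}$.
\end{lemma}

\pf Let $Z=G\circledast1$, and fix $\nu'$ with $\nu<\nu'<\min(\frac12,H(2-H))$.

\step1 We show that, for small $|h|$ and all $p$,
\begin{equation}\label{lin}
\|\Delta_hu(t,x)-\sigma(u(t,x))\Delta_hZ(t,x)\|_p\ls|h|^{\nu'}.
\end{equation}
Let $l=|h|^{1-H}$, $t'=t-l^2$ and $g(s,y)=\Delta_hG_{t-s}(x-y)$. We have
$$\int_0^{t'}(\|g\|_*^2+\|g\|_{L^2}^2)ds\ls h^2l^{2H-2}=|h|^{2H(2-H)}.$$
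So, by \eqref{basic}, the noise before time $t'$ contributes $O(|h|^{H(2-H)})$ to both terms in \eqref{lin}. In the remaining part, replacing $\sigma(u(t,x))$ by $\sigma(u(t',x))$ costs $O(l^H|h|^H)=O(|h|^{H(2-H)})$, by \eqref{holder}. We are left with $\int_{t'}^t\int gf\,dX$, where $f(s,y)=\sigma(u(s,y))-\sigma(u(t',x))$.

Let $l'=l|h|^{-a}$ with $a>0$ small. Let $\pi$ be the projection onto $[x-l',x+l']$, and put $\tilde f(s,y)=f(s,\pi y)$. Then $M_p(\tilde f)\ls l'^H$ and $N_p(\tilde f)\ls1$. By \eqref{c2}, the integral of $g\tilde f$ is $O(l'^H|h|^H+|h|^{1/2})$, which is $O(|h|^{\nu'})$ for small $a$. In the integral of $g(f-\tilde f)$, we may multiply $g$ by a smooth cutoff which vanishes for $|y-x|\le l'/2$ and equals $1$ for $|y-x|\ge l'$. By Gaussian decay, the $W^1$ norm of the product is $O(|h|^n)$ for every $n$, uniformly in $s\in[t',t)$. Another application of \eqref{basic} proves \eqref{lin}.

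\step2 We show that, for every $n$,
\begin{equation}\label{ball}
P\big(\operatorname{osc}_{[x,x+h]}u(t,\cdot)\le h^{H+\e/2}\big)\ls h^n.
\end{equation}
Fix an integer $N$, and consider the $N$ consecutive increments of $Z(t,\cdot)$ with step $h/N$, starting at $x$. The spectral density of $Z(t,\cdot)$ is $c_H(1-e^{-t\xi^2})|\xi|^{-1-2H}$. After division by $h^H$, the covariance matrix of these increments therefore converges, as $h\to0$, to the corresponding non-singular matrix for fractional Brownian motion, uniformly in $t\ge t_0$. So the probability that all of them are at most $2h^{H+\e/2}$ in absolute value is $O(h^{N\e/2})$. Since $\sigma\ge1$ and $\nu'>H+\e$, estimate \eqref{lin} and Chebyshev's inequality give \eqref{ball}, on taking $N$ and $p$ large.

\step3 Let $Z'$ be defined from $X'$ as $Z$ is from $X$. By \eqref{lin} for $u$ and for $v$,
$$\|\Delta_hd-F_1\Delta_hZ-F_2\Delta_hZ'\|_p\ls|h|^{\nu'},$$
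and $|F|\ls|d|+\theta$. The increments of $u,v,Z,Z'$ are $O(|h|^H)$ in every $L^p(\Omega)$. Consider a grid of mesh $R^{100}$ in $I$. By Chebyshev's inequality, \eqref{ball} and a union bound, outside an event of probability $O(R^{11})$ the three statements hold for all grid points and all intervals between grid points, with $\e/2$ in place of $\e$ and $(\nu+\nu')/2$ in place of $\nu$. By Kolmogorov's criterion, outside another such event the $1/4$-H\"older constants of $u$ and $v$ on $I$ are at most $R^{-1}$. Moving a point to the grid then changes $u$ and $v$ by $O(R^{24})$. Since $h\ge R^{10}$, this error is absorbed by the change of exponents. \qed

\section{An auxiliary result}\label{appB}

\begin{lemma}\label{weier}
Let $\sigma$ be given by \eqref{sigh}. There are $c,C>0$ such that, for $0<|a|\le1/2$, the function $g(z)=\sigma(z)-\sigma(z-a)$ has oscillation at least $c|a|^\beta$ on every interval of length $C|a|$.
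\end{lemma}

\pf Choose $i\ge1$ with $1\le2^i|a|<2$. The function $g$ is a sum of sinusoids with frequencies $2^j$, $j\ge0$. The $i$-th has amplitude at least $c|a|^\beta$, and the $j$-th has amplitude at most $C2^{j(1-\beta)}|a|$.

Apply the $n$-th power of the difference operator with step $\pi2^{-i}$. It multiplies the $j$-th amplitude by $|2\sin(\pi2^{j-i-1})|^n$. This factor is $0$ for $j>i$, equals $2^n$ for $j=i$, and is at most $\pi2^{n/2}2^{j-i}$ for $j<i$. Since $\beta<2$, the terms with $j<i$ have total amplitude at most $C2^{n/2}|a|^\beta$. Fix $n$ large. Then the $n$-th difference of $g$ is at least $c2^{n-1}|a|^\beta$ in absolute value at some point of every interval of length $\pi2^{-i}$. On the other hand, this difference is at most $2^{n-1}$ times the oscillation of $g$ over the $n+1$ points involved. The lemma follows with intervals of length $(n+1)\pi|a|$. \qed

\end{document}
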